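\documentclass[11pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem*{convention}{Convention}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\defn}[1]{\textbf{#1}}

\title{Smooth aperiodic flows transverse to foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

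\begin{document}
\maketitle

\begin{abstract}
We determine which $C^2$ foliations of closed atoroidal 3-manifolds force every transverse flow to have a closed orbit. Buckminster and Rosevear did this in finite depth, with aperiodic flows of class $C^1$. We make no assumption on depth. Our aperiodic flows are $C^\infty$, except for one explicit family of foliations, none of finite depth, where they are $C^1$. The main tool is a $C^\infty$ plug of Schweitzer type, whose construction also disproves Harrison's Loxodromic Mapping Conjecture.
\end{abstract}

\section{Introduction}

A flow transverse to the fibers of a hyperbolic surface bundle always has a closed orbit, and so does a flow transverse to a foliation with a Reeb component \cite{Nov}. With no foliation to constrain it, a smooth flow on a closed 3-manifold need not have any \cite{Ku}. Following Buckminster and Rosevear \cite{BR}, say that a foliation \defn{forces closed orbits} if every transverse flow has one, and call a flow with none \defn{aperiodic}. They raised the following question.

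\begin{question}\label{q}
Which foliations force closed orbits?
\end{question}

They answered it for $C^2$ foliations of finite depth on atoroidal manifolds. Such a foliation forces closed orbits exactly when it is a $C^0$ limit of foliations with a locally top-depth region that is not a product. Otherwise it has a transverse aperiodic flow of class $C^1$. They left higher regularity open, and pointed to a conjecture of Harrison as an obstacle to reaching $C^3$. We remove the depth hypothesis, replace their flows by smooth ones, and disprove the conjecture.

\subsection*{Results}
Let $M$ be a closed, connected, oriented 3-manifold which is atoroidal, meaning that $\pi_1M$ contains no $\Z^2$. Let $\F$ be a cooriented $C^2$ foliation of $M$.

A \defn{region} is a nonempty connected open union of leaves, possibly all of $M$. It is a \defn{product} if some smooth transverse flow has no complete orbit in it. Its metric completion is then a foliated interval bundle. A region $U$ is \defn{one-way} if no positive closed transversal in $U$ is freely homotopic in $U$ to a negative one. A \defn{transverse measure} will always be holonomy invariant, nonatomic, locally finite and of full support.

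One family has to be singled out. Call $\F$ \defn{resonant} if the following hold.
\begin{enumerate}
\item[(R1)] $M$ is the mapping torus of a pseudo-Anosov map $\psi$ of a closed translation surface $(L,dx,dy)$, with $\psi^*dx=\lambda\,dx$ and $\psi^*dy=\lambda^{-1}dy$ for some $\lambda>0$.
\item[(R2)] An iterate of $\psi$ which fixes a cone point fixes each of its prongs.
\item[(R3)] The fiber $L$ is a leaf and $M\setminus L$ is a product. The union of the noncompact leaves is nonempty, and each of its components has a transverse measure of class $[dx]$.
\end{enumerate}
A typical example is given on $L\times[0,1]$ by $dt+u(t)\,dx=0$, where $u\geq0$ is a bump function.

\begin{mainthm}[Characterization Theorem]\label{A}
The foliation $\F$ forces closed orbits if and only if
\begin{enumerate}
\item $\F$ has a one-way region that is not a product, and
\item $\F$ is not resonant.
\end{enumerate}
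If (1) fails, there is a $C^\infty$ transverse aperiodic flow. If (2) fails, there is a $C^1$ transverse aperiodic flow.
\end{mainthm}

Resonant foliations never have finite depth, so the theorem of \cite{BR} holds with smooth flows.

\begin{maincor}\label{B}
If $\F$ has finite depth and does not force closed orbits, then it has a $C^\infty$ transverse aperiodic flow.
\end{maincor}

At the other extreme, the answer is especially simple. The ``if'' direction below is in \cite{BR}.

\begin{maincor}\label{C}
Suppose every leaf of $\F$ is dense. Then $\F$ forces closed orbits if and only if it has no holonomy. If it has holonomy, it has a $C^\infty$ transverse aperiodic flow.
\end{maincor}

The approximation criterion of \cite{BR} is false without the depth hypothesis (Example \ref{ex}), so Theorem \ref{A} has to take a different form.

The Loxodromic Mapping Conjecture \cite{Ha,HP} concerns $C^3$ diffeomorphisms of $S^2$ whose only periodic points are a source and a sink. It asserts that if one orbit joins the source to the sink, then the dynamics is north--south.

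\begin{mainthm}[Failure of the Loxodromic Mapping Conjecture]\label{D}
There is a $C^\infty$ diffeomorphism of $S^2$ whose only periodic points are a hyperbolic source and a hyperbolic sink, which has an orbit joining them, and which has a nonempty compact invariant set containing neither.
\end{mainthm}

We do not know whether a resonant foliation has a smooth transverse aperiodic flow. We also leave Question \ref{q} open below class $C^2$ and on toroidal manifolds, although our constructions of flows do not use atoroidality.

\subsection*{Historical context and motivation}
\subsubsection*{Plugs}
Schweitzer \cite{Sch} broke closed orbits by trapping them on a Denjoy minimal set, which limits his flows to class $C^1$. Harrison \cite{Ha} reached class $C^2$ by placing the minimal set on a fractal torus. K.~Kuperberg's smooth plug \cite{Ku} works by self-insertion, and \cite{BR} notes the difficulty of making it transverse to a foliation. Our plug is a small perturbation of a smooth field of Schweitzer's shape, so it is no harder to insert than his. We take from \cite{BR} the ideas of inserting plugs along attracting holonomy, of funneling a disk into the trapped set, and of reducing to base regions.

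\subsubsection*{Renormalization near the identity}
Berger, Gourmelon and Helfter \cite{BGH}, extending work of Turaev, showed that any diffeomorphism of an annulus which is isotopic to the identity with compact support is a return map of a diffeomorphism close to the identity. On a circle this is ruled out by the distortion estimate behind Denjoy's theorem. This difference is what makes a smooth plug possible. Lemma \ref{passage} is a version for flows of a special case of their theorem, and its proof uses their conjugation trick.

\subsection*{Proof techniques}
For the plug, we begin with a flow on a thickened torus that has a band of closed orbits and a wandering box. A small perturbation makes orbits drift across the band, and we arrange that the new flow is a copy of the old one with much longer closed orbits. We iterate and pass to a limit, as in the method of Anosov and Katok \cite{AK}.

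For the characterization, we show that a minimal non-product region either admits a plug or has its holonomy governed by one cohomology class. In the second case Lefschetz numbers in finite covers give a free homotopy class of nonzero Fuller index. Hyperbolic geometry bounds the length of the transversals in a suitable such class, unless $\F$ is resonant.

\subsection*{Organization}
Section \ref{s2} collects background. Section \ref{s3} produces closed orbits. Section \ref{s4} constructs and inserts the smooth plug, and proves Theorem \ref{D}. Section \ref{s5} shows that one of these two methods always applies. Section \ref{s6} builds the aperiodic flows and proves Theorem \ref{A} and its corollaries.

\section{Background}\label{s2}

\subsection{Foliations and flows}
As in \cite{BR}, leaves are smooth, flows are generated by nonsingular, continuous, uniquely integrable vector fields, and a flow is $C^k$ if its field is. We use the same letter for a field and its flow. Transverse flows are positively transverse. We write $\T=\R/\Z$.

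Fix a metric on $M$. An \defn{$\eps$-transversal} is a positive transversal making angle at least $\eps$ with the leaves. Compactness of $M$ gives the following.
\begin{enumerate}
\item[(C)] For each $\eps>0$ there is $\delta>0$ such that an $\eps$-transversal of length $2$ meets every leaf that comes within $\delta$ of its midpoint.
\end{enumerate}
Thus the closed or bi-infinite $\eps$-transversals in an open saturated set $U$ all lie in one compact subset of $U$. Also, an orbit that meets the closure of a saturated set meets the set itself.

A transverse flow is \defn{transient} on $U$ if it has no complete orbit in $U$. Its orbit segments in $U$ then have bounded length, and nearby flows are transient too. If $U$ is a region, these segments run from a \defn{lower border leaf} to an \defn{upper border leaf}. The two may coincide, and the frontier of $U$ is the closure of their union.

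\begin{lemma}\label{glue}
If every component of an open saturated set $W$ is a product, then some smooth transverse flow is transient on $W$.
\end{lemma}
\begin{proof}
Let $X$ be any smooth transverse field. By (C), only finitely many components $W_i$ contain a complete orbit of $X$. Let $X_i$ be transient on $W_i$. All convex combinations of these fields are $\eps$-transverse for one $\eps$, so their complete orbits in $W_i$ lie in one compact set. Interpolate inside each $W_i$ between $X_i$ on that set and $X$ outside a larger compact set.
\end{proof}

\subsection{Saturated sets}
We use the Poincar\'e--Bendixson theory of $C^2$ foliations in the following form.

\begin{theorem}[Cantwell--Conlon, Hector, Sacksteder]\label{lms}
Every region $U$ contains a leaf that is closed in $U$, or has a transverse measure, or contains a nonproper leaf with nontrivial linear holonomy.
\end{theorem}

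Indeed, $\F|_U$ has a minimal set \cite{CC81}. If this is not a closed leaf of $U$, then either it is all of $U$ and has no holonomy, which gives a transverse measure, or it contains a resilient leaf \cite[I, Chapters 8--9]{CC}. A resilient leaf yields a nonproper leaf with nontrivial linear holonomy; see also \cite{DKN}.

Given a smooth transverse flow, the metric completion $\widehat U$ of a region has an octopus decomposition \cite[I, \S5.2]{CC}. It is the union of a compact connected \defn{nucleus} $N$ and finitely many arms $B\times[0,1]$, where $B$ is connected and noncompact and the intervals are orbit segments. The flow enters $N$ along a surface $R_-$, exits along a surface $R_+$, and is tangent to the rest of $\partial N$. Each $B$ deformation retracts to the union of $\partial B$ and a graph, so $\pi_1N$ is a free factor of $\pi_1U$. The next lemma assembles standard facts.

\begin{lemma}\label{product}
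Suppose $\F$ has no sphere or torus leaves and $U\neq M$. Then $R_+$ and $R_-$ are nonempty. If $R_+$ is connected and $\pi_1R_+\to\pi_1N$ is onto, then $U$ is a product.
\end{lemma}
\begin{proof}
If $R_+$ or $R_-$ is empty, there are no arms and $\partial N$ is a union of closed leaves of total Euler characteristic zero, which is impossible.

The complement of $R_+$ in its leaf has no relatively compact component. So $R_+$ is $\pi_1$-injective in its leaf, and hence in $M$ \cite{Nov}. Thus $\pi_1R_+\to\pi_1N$ is an isomorphism, and $N\cong R_+\times[0,1]$ by \cite[Theorem 10.2]{He} and the Poincar\'e conjecture.

If $\partial R_+\neq\emptyset$, cut $N$ into a ball along product disks. By the general position theorem of Roussarie and Thurston \cite{Rou,Th}, the disks can be chosen with only saddle tangencies, and then by an index count they have none. The ball is foliated by disks, by Reeb stability and Novikov's theorem. Hence a transverse field which is tangent to the product disks, and unchanged on the arms, has no complete orbit in $U$. It gives a flow on $M$ as in Lemma \ref{glue}.

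If $R_+$ is closed, it has negative Euler characteristic, and the foliation is isotopic to one transverse to the intervals \cite{Bri}. Removing a tube around a smooth transverse arc isotopic to an interval reduces this to the previous case.
\end{proof}

\subsection{Base regions}
A \defn{base region} is a region that is not a product, but all of whose proper subregions are. This is our substitute, in arbitrary depth, for the notion of the same name in \cite{BR}.

\begin{lemma}\label{base}
Every non-product region contains a base region. The base regions are pairwise disjoint and finite in number.
\end{lemma}
\begin{proof}
Let $\{U_\alpha\}$ be a chain of non-product regions, and let $Z$ be the closure of $\bigcup(M\setminus U_\alpha)$. Suppose all components of $M\setminus Z$ are products. By Lemma \ref{glue} and (C), there is a flow each of whose orbits meets some $M\setminus U_\alpha$. This is an open condition on the orbit, so by compactness one $\alpha$ serves for all orbits. Then $U_\alpha$ is a product, a contradiction. So the chain has a non-product lower bound, and Zorn's lemma applies.

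Let $U\neq U'$ be base regions and let $V$ be a component of $U\cap U'$. It is a proper subregion of both, hence a product. Each of $U,U'$ meets the frontier of $V$ and so contains a border leaf, and no border leaf lies in both. Say the upper border leaf $F$ lies in $U$ and the lower one does not. Take a flow transient on $U\setminus\overline F$. It has a complete orbit in $U$, which must meet $F$. Followed backward, this orbit crosses $V$ and leaves $U$, a contradiction.

Finally, each base region contains a complete orbit of a fixed flow, and so by (C) contains a ball of definite radius.
\end{proof}

\subsection{Suspended and coherent regions}
A region $W$ is \defn{suspended over} a leaf $L$ if $L$ is closed in $W$ and $W\setminus L$ is a product with both border leaves equal to $L$. A smooth flow transient on $W\setminus L$ then has a return map $\varphi\colon L\to L$, and $W$ is its mapping torus. The corresponding infinite cyclic cover $L\times\R$ is a foliated bundle whose fibers are orbits, and $\pi_1L$ acts on a fiber by holonomy.

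The leaves of $L\times\R$ through global fixed points of this action are the \defn{level leaves}. Each one separates, so a positive transversal crosses it at most once. The components of the complement of their union are the \defn{gaps}. A gap is homotopy equivalent to $L$, and we identify it with its image, a product region in $W\setminus L$.

\begin{definition}\label{coherent}
A region is \defn{coherent} if either
\begin{enumerate}
\item[(i)] it has a transverse measure, or
\item[(ii)] it is suspended over a leaf $L$, it has a gap, and there is $j\in H^1(L;\R)$ such that every gap has a transverse measure of class $j$.
\end{enumerate}
\end{definition}

A suspended region without gaps is fibered by its leaves and satisfies (i). In case (ii), the measure identifies a fiber of each gap with $\R$ so that $g\in\pi_1L$ translates by $-j(g)$. Thus $j\neq0$, and any one gap determines $j$ up to a positive factor. Deck transformations permute the gaps, so
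\[
\varphi^*j=\lambda j\quad\text{for some }\lambda>0 .
\]

\begin{lemma}\label{oneway}
Coherent regions are one-way.
\end{lemma}
\begin{proof}
In case (i), the class of the measure is positive on positive closed transversals. In case (ii), a positive closed transversal either has positive degree over the circle, or has degree zero and lifts to a loop in a gap, on which $j$ is positive. The degree, and in degree zero the sign of $j$, are invariants of free homotopy.
\end{proof}

\section{Forcing closed orbits}\label{s3}

\subsection{Overview}
The goal of this section is the positive direction of Theorem \ref{A}, in the following form.

\begin{theorem}\label{force}
If $\F$ is not resonant and has a coherent region $U$ that is not a product, then $\F$ forces closed orbits.
\end{theorem}

A Reeb component forces closed orbits \cite{Nov}; see \cite[\S3]{BR} for a proof. So we may make the following assumption.

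\begin{convention}
In this section $\F$ has no Reeb component. By Novikov's theorem its leaves are $\pi_1$-injective and its closed transversals are essential. In particular no leaf is a torus.
\end{convention}

\subsection{An essential homotopy class}
Let $X$ be a smooth transverse flow and $c$ a free homotopy class in $U$. Suppose the closed orbits in $U$ representing $c$, multiple covers included, have bounded length. By (C) they form a compact set, and they have a Fuller index $\ind(X,c)\in\Q$ \cite{Fu}. It vanishes if there are no such orbits, and it is constant along homotopies of $X$ with a uniform length bound. If $X$ has a cross section which $c$ meets $n$ times, then $n\ind(X,c)$ is the index of the corresponding fixed points of the $n$th return map.

We say that a closed 1-form $\omega$ \defn{grows} along a family of paths if there are $\kappa,C>0$ with
\[
\int_\sigma\omega\ \geq\ \kappa\,|\sigma|-C
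\]
for every subpath $\sigma$, where $|\sigma|$ is the length.

The next proposition replaces the endperiodic theory used in \cite{BR}. Its ingredients are familiar from Fried \cite{Fr}, Long--Niblo \cite{LN} and Friedl--Vidussi \cite{FV}.

\begin{proposition}\label{essential}
Let $U$ be a non-product region and $X$ a smooth transverse flow. If some closed 1-form on $U$ grows along the complete orbits of $X$ in $U$, then $\ind(X,c)\neq0$ for some $c$.
\end{proposition}
\begin{proof}
The growth hypothesis makes all the indices defined. Suppose they all vanish. Let $N$ be a nucleus. Growth is an open condition on the cohomology class in $N$, so we may take this class to be integral. Attach $R_-\times(-\infty,0]$ and $R_+\times[0,\infty)$ to $N$, with $X=\partial_t$ there, and call the result $N^*$. Represent the class by a form which, outside a compact set, is $dt$ plus a form pulled back from $R_\pm$.

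A long orbit segment in $N$ stays near the complete orbits except for a bounded time at its ends. So the form grows along all orbits of $N^*$. Its average under the flow over a long time is then positive on $X$, and defines a fibration $N^*\to\T$. Let $E$ be a generic fiber and $f$ its return map. The fixed points of $f^n$ have total index zero for every $n\geq1$.

If $U=M$, then $E$ is a closed surface. It is not a union of tori, so $\chi(E)\neq0$. The Lefschetz numbers of the powers of $f$ satisfy a linear recurrence that can be run backward. If they vanish for $n\geq1$, they vanish for $n=0$, a contradiction.

Suppose $U\neq M$. There are no sphere leaves, since otherwise $\F$ is a fibration and $U$ is a product. Let $E_+$ be the part of $E$ in $R_+\times[0,\infty)$, and put $E_0=(E\cap N)\cup E_+$. Then $f$ induces a self-map of the finite complex $E_0/E_+$ which is constant near the base point. By the Lefschetz--Hopf theorem,
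\[
\sum_i(-1)^i\operatorname{tr}\big(f_*^n\mid H_i(E_0,E_+;\Q)\big)=0\qquad(n\geq1).
\]
Let $V_i$ be the direct limit of $H_i(E_0,E_+;\Q)$ under $f_*$. It has finite dimension, and $f_*$ acts on it invertibly with the same traces. Write a bar for the infinite cyclic cover, so that $\overline{N^*}=E\times\R$. We have $E=\bigcup f^{-n}E_0$, and the orbits through $R_+$ form a copy of $R_+\times\R$. Hence
\[
V_i=H_i\Big(E,\ \bigcup_n f^{-n}E_+;\Q\Big)=H_i(\overline N,\overline R_+;\Q).
\]
Since $R_\pm\neq\emptyset$, the manifold $N$ is obtained from $R_+$, up to homotopy, by attaching 1-cells and 2-cells. So $V_0=0$. Also $V_2$ is a finite-dimensional submodule of a free $\Q[t^{\pm1}]$-module, so $V_2=0$. Thus $f_*$ is nilpotent as well as invertible on $V_1$, and $V_1=0$. It follows that $H_1(N,R_+;\Q)=0$, so $R_+$ is connected.

The same argument applies in every connected finite cover of $N$. Indeed, the number of closed lifts of a closed orbit depends only on its conjugacy class in $\pi_1N$. As $\pi_1N$ is a free factor of $\pi_1U$, this class is determined by $c$. So the total indices still vanish, and the preimage of $R_+$ is connected.

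Let $H$ be the image of $\pi_1R_+$ in $G=\pi_1N$, and suppose $g\in G\setminus H$. The double of $N$ along $R_+$ has fundamental group $G*_HG$, which is residually finite by \cite{He87} and geometrization. So some finite quotient distinguishes the two copies of $g$. The elements of $G$ whose two copies agree in this quotient form a proper subgroup of finite index containing $H$. In the corresponding cover the preimage of $R_+$ is disconnected. Hence $H=G$, and Lemma \ref{product} shows that $U$ is a product, a contradiction.
\end{proof}

\subsection{Bounding the length of transversals}
Call a class $c$ in $U$ \defn{bounded} if, for each $\eps$, the closed $\eps$-transversals in $U$ representing $c$ have bounded length. In this subsection $U$ is coherent of type (ii). Let $\omega$ be a closed form on $L$ representing $j$, pulled back to $L\times\R$.

\begin{lemma}\label{growth}
The form $\omega$ grows along the $\eps$-transversals contained in any given compact set $Q\subset L\times\R$.
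\end{lemma}
\begin{proof}
By (C) and compactness, there are finitely many level leaves and a neighborhood of the union of all level leaves with the following property. An $\eps$-transversal in $Q$ crosses one of these leaves, or ends, within length $1$ of any visit to the neighborhood. Each leaf is crossed at most once. So after deleting a bounded number of arcs of length at most $2$, the transversal lies in a fixed compact subset of the union of the gaps. This set meets finitely many gaps. On it, each $\eps$-transversal of length $1$ has definite mass for the transverse measure, and the mass of any transversal differs from the integral of $\omega$ by a bounded amount.
\end{proof}

\begin{lemma}\label{bounded}
Suppose a class $c$ of degree $n\geq1$ over the circle is not bounded. Then $L$ is closed, $\varphi$ is isotopic to a pseudo-Anosov map $\psi$, and $\lambda$ or $\lambda^{-1}$ is its dilatation $\mu$.
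\end{lemma}
\begin{proof}
Let $\gamma_k$ be closed $\eps$-transversals in the class $c$ with lengths tending to infinity. By (C), every arc going at most twice around some $\gamma_k$ lifts to a fixed compact set $Q=S\times[0,2n+1]$. Here $S\subset L$ is a compact connected $\pi_1$-injective subsurface, with $S=L$ if $L$ is closed.

If $\lambda=1$, then $j$ is the restriction of a class on $U$. The integral of $\omega$ over one turn of $\gamma_k$ is then bounded in terms of $c$, contradicting Lemma \ref{growth}. So $\lambda\neq1$.

There are no sphere leaves, so $M$ is irreducible with infinite fundamental group \cite[II, Chapter 9]{CC}. By geometrization it is hyperbolic. The universal cover $\widetilde Q$ maps properly to $\mathbb H^3$. A primitive of $\omega$ on $\widetilde Q$ is Lipschitz, so by Lemma \ref{growth} the $\eps$-transversals in $\widetilde Q$ are uniform quasigeodesics of $\widetilde Q$.

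A lift of $\gamma_k$ to $\mathbb H^3$ is invariant under a loxodromic $g_k$ in a fixed conjugacy class. Let $p_k$ be a point of the lift at maximal distance $d_k$ from the axis. Choose the lift so that the two turns centered at $p_k$ come from $\widetilde Q$, with $p_k$ in a fixed compact set. The distance from $p_k$ to $g_kp_k$ tends to infinity in $\widetilde Q$, hence in $\mathbb H^3$. Therefore $d_k\to\infty$. Along a subsequence, the $d_k$-neighborhoods of the axes converge to a horoball, and the lifts converge to a bi-infinite path $\beta$ in $\widetilde Q$ along which $\omega$ grows. This path is proper and lies in the horoball, so both of its ends tend to one point of $\partial\mathbb H^3$.

If $L$ is not closed, $\pi_1S$ is a finitely generated free subgroup of $\pi_1M$. By tameness and the covering theorem \cite{Ag,CG,Can}, it is convex cocompact. Then $\beta$ is a quasigeodesic of $\mathbb H^3$, which is impossible. So $L$ is closed, $U=M$, and the monodromy is pseudo-Anosov.

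By Cannon and Thurston \cite{CT}, the inclusion $\widetilde L\to\mathbb H^3$ extends continuously to the circle at infinity, and it identifies two points only if they are joined by a possibly singular leaf of an invariant foliation of $\psi$. So $\beta$ stays a bounded distance from such a leaf, say an unstable one, and $\omega$ grows along that leaf. The leaf is dense in $L$. Hence $|\int_\sigma\omega|$ is comparable to $|\sigma|$ for all long regular unstable segments $\sigma$. Thus $a_k=|\int_{\psi^k\sigma}\omega|$ is comparable to $\mu^k$. But $\psi^*j=\lambda j$ gives $a_{k+1}=\lambda a_k+O(1)$, so $\lambda=\mu$. A stable leaf gives $\lambda=\mu^{-1}$ in the same way.
\end{proof}

\begin{lemma}\label{rotated}
Suppose $L$ is closed with pseudo-Anosov monodromy $\psi$. Let $o$ be a singular point of least period $n$ whose prongs are not all fixed by $\psi^n$. Then the class $c$ of its suspended orbit is bounded.
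\end{lemma}
\begin{proof}
A deck transformation representing $c$ acts on $\widetilde L\times\R$ by $(p,t)\mapsto(\Phi p,t+n)$, where $\Phi$ lifts $\varphi^{-n}$. On the circle at infinity, $\Phi$ cyclically permutes the endpoints of the prongs at a lift of $o$, so it has no fixed point there. Let $u$ be a primitive of $\omega$ on $\widetilde L$. Then $u\circ\Phi=\lambda^{-n}u+O(1)$.

One turn of a closed $\eps$-transversal in the class $c$ projects to a uniform quasigeodesic from some $p$ to $\Phi p$, along which $\omega$ grows. If the lengths tend to infinity, then along a subsequence $p$ and $\Phi p$ converge to distinct points at infinity. The quasigeodesics then all meet one compact set. So $u(p)\to-\infty$ and $u(\Phi p)\to+\infty$, contradicting the formula for $u\circ\Phi$.
\end{proof}

\subsection{Proof of the forcing theorem}
\begin{proof}[Proof of Theorem \ref{force}]
It suffices to find a smooth transverse flow $X_0$ and a bounded class $c$ with $\ind(X_0,c)\neq0$. Indeed, let $X$ be any continuous transverse field and let $X_k\to X$ be smooth. The linear homotopies from $X_0$ to $X_k$ are $\eps$-transverse for one $\eps$. So each $X_k$ has a closed orbit in the class $c$, of bounded length, and these subconverge to a closed orbit of $X$.

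If $U$ has a transverse measure, a form representing its class grows along the $\eps$-transversals in any compact subset of $U$. So all classes are bounded, and Proposition \ref{essential} applies to any $X_0$.

In case (ii), let $X_0$ be transient on $U\setminus L$. A form dual to $L$ grows along its complete orbits in $U$. Proposition \ref{essential} gives a class of nonzero index, necessarily of positive degree. Suppose it is not bounded. By Lemma \ref{bounded}, $j$ is an eigenvector of $\psi^*$ with eigenvalue $\mu^{\pm1}$. This happens only if the invariant foliations are orientable with orientations preserved by $\psi$, and then the eigenvalue is simple \cite{BB,McM}. So (R1) and (R3) hold with $j=[dx]$. As $\F$ is not resonant, (R2) fails, and Lemma \ref{rotated} gives a bounded class $c$. The point $o$ has index $1$ for $\psi^n$ and is alone in its Nielsen class, so $\ind(X_0,c)=1$.
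\end{proof}

\section{Smooth plugs and breaking closed orbits}\label{s4}

\subsection{Overview}
A \defn{plug} is a modification of a flow in the interior of a flow box $S\times[-1,1]$, where $S$ is a compact surface, with two properties. The box contains no closed orbit, and an orbit that crosses the box exits directly above the point where it entered. Orbits that enter and never exit are \defn{trapped}. Inserting a plug creates no closed orbits and destroys those it traps.

We build a smooth trap in \S\ref{s42} and \S\ref{s43}, without reference to foliations. We then use it to prove Theorem \ref{D} and the Plug Insertion Lemma \ref{insert}.

\subsection{Slow passages}\label{s42}
Let $I$ be a bounded open interval and let $\A=\T\times I$, with coordinates $(y,r)$. A \defn{passage} is a smooth field
\[
\partial_y+v(x)\,\partial_x+Z\qquad\text{on }[0,1]\times\A,
\]
where $v>0$ is constant near each endpoint, and $Z$ is tangent to the annuli $\{x\}\times\A$ and compactly supported in $(0,1)\times\A$. Its \defn{output} is the diffeomorphism of $\A$ obtained by following orbits from $x=0$ to $x=1$.

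\begin{lemma}\label{passage}
Let $h$ be an orientation-preserving smooth diffeomorphism of $\T$, and let $I'\subset I$ be a compact interval. There are passages arbitrarily $C^\infty$-close to $\partial_y$ whose output $G$ equals $h\times\id$ on $\T\times I'$ and satisfies $r\circ G\geq r$ everywhere.
\end{lemma}
\begin{proof}
Call a diffeomorphism of $\A$ \emph{attainable} if, on each compact set, it agrees with outputs of passages arbitrarily close to $\partial_y$.

\emph{Step 1: Composition.} Two passages can be rescaled in $x$ and placed one after the other. Join them by a stretch on which $Z=0$ and $v$ interpolates between their end values. Multiplying $v$ there by $1-s\beta(x)$, where $\beta$ is a fixed bump function with a plateau at $1$ and $s\in[0,1)$, we can make the time $\int dx/v$ spent in the stretch an integer. The outputs then compose, and the new passage tends to $\partial_y$ as the two given ones do. So attainable maps are closed under composition.

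\emph{Step 2: Two sources of attainable maps.} Let $E_x$ be a compactly supported isotopy of $\A$ starting at the identity and stationary near $x=0,1$. Let $\mathrm{Rot}_t(y,r)=(y+t,r)$, and let $1/\eps$ be a positive integer. The curves $x\mapsto(x,\mathrm{Rot}_{x/\eps}E_x(p))$ are the orbits of a passage with output $E_1$, for which
\[
v=\eps,\qquad Z=\eps\,(\mathrm{Rot}_{x/\eps})_*\big(\dot E_x\circ E_x^{-1}\big).
\]
If the $E_x$ commute with rotations, this passage tends to $\partial_y$ as $\eps\to0$. Hence every map
\begin{equation}\label{fibered}
(y,r)\mapsto(y+b(r),a(r)),
\end{equation}
with $a$ an increasing diffeomorphism of $I$, is attainable.

Next we claim that $G$ is attainable whenever
\begin{equation}\label{trick}
G=A_iE_iB_i\quad\text{for all }i,
\end{equation}
where $A_i,B_i$ are attainable, $E_i\to\id$ smoothly on compact sets, and $\bigcup_iB_i(K)$ is relatively compact for each compact $K$. Given $K$, cut off the $E_i$ away from $\bigcup_iB_i(K)$. They become the ends of isotopies that have a common compact support and tend to the trivial isotopy. Given a tolerance, first fix $\eps$ small. Then choose $i$ so large that the field $Z$ above is small. Only then choose passages for $B_i$ on $K$ and for $A_i$ on $E_iB_i(K)$, and compose the three. This proves the claim.

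In particular, a diffeomorphism $G$ which is a smooth limit on compact sets of attainable maps $G_i$ is attainable, since $G=(GG_i^{-1})G_i$.

\emph{Step 3: The map $h\times\id$ is attainable.} For the formulas in this step, identify $I$ with $\R$. Closeness to $\partial_y$ keeps its original meaning. For a smooth function $c\colon\T\to\R$ and $\eta>0$, put
\[
V_c(y,r)=(y,r+c(y)),\qquad D_\eta(y,r)=(y,\eta r),\qquad S(y,r)=(y+r,r).
\]
The maps $D_\eta$ and $S$ have the form \eqref{fibered}. Since $V_c=D_\eta^{-1}V_{\eta c}D_\eta$, letting $\eta\to0$ in \eqref{trick} shows that $V_c$ is attainable.

On a compact set where $r>-T$, conjugating $V_c$ by the change of coordinate $r\mapsto\log(r+T)$ gives the map $(y,e^{c(y)}(r+T)-T)$. Composing with $V_{T-Te^c}$ shows that $(y,e^{c(y)}r)$ is attainable.

Lift $h$ to $\R$ and take $c(y)=h(y)-y$. A direct computation gives
\[
V_{-c\circ h^{-1}}\,S\,V_c\,(y,r)=\big(h(y)+r,\ h^{-1}(h(y)+r)-y\big).
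\]
Call this map $G_1$. As $\eta\to0$, the maps $D_\eta^{-1}G_1D_\eta$ converge to $(h(y),r/h'(y))$, which is therefore attainable. Precomposing with $(y,h'(y)r)$ gives $h\times\id$.

\emph{Step 4: Monotonicity.} Take a passage close to $\partial_y$ whose output $G_0$ is $h\times\id$ near $\T\times I'$. Near the ends of $\A$ it is a rotation. So each of the two components of $I\setminus I'$ contains a compact interval $[s,s']$ such that $G_0$ preserves $\T\times[s,s']$ and preserves $r$ outside these two annuli. Choose a compactly supported diffeomorphism $a\geq\id$ of $I\setminus I'$ with $a(s)\geq s'$ for both intervals. By Step 2, $\id\times a$ is exactly the output of passages close to $\partial_y$. Take $G=(\id\times a)G_0$.
\end{proof}

\subsection{The trap}\label{s43}
A \defn{model field} on $\T^2$ is a field $Y_w=\partial_y+w(x)\partial_x$, where $w\geq0$ is smooth and its zero set $J_w$ is a closed arc, neither a point nor all of $\T$. Its closed orbits fill the annulus $J_w\times\T$, and the other orbits spiral from one side of this annulus to the other. We also regard $Y_w$ as a field on $\T^2\times[-\rho,\rho]$. A compact subset of this manifold is \defn{wandering} if it misses the closed orbits, meets each orbit in a connected set, and misses $o\times[-\rho,\rho]$ for some nonclosed orbit $o\subset\T^2$.

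Let $P=\T^2\times[-3,3]$, with last coordinate $r$.

\begin{proposition}\label{trap}
Let $Y$ be a model field and let $B=B_0\times[-3,3]$ be wandering. Let $X_0$ be a smooth field on $P$ with $X_0=Y$ for $|r|\leq2$ and $dr(X_0)>0$ elsewhere. Let $\Pi$ be a smooth field supported in $B$, with $dr(\Pi)>0$ wherever $\Pi\neq0$. Then there are smooth fields $X$, arbitrarily $C^\infty$-close to $X_0$, such that:
\begin{enumerate}
\item on $B\cup\{|r|\geq2\}$ we have $X=X_0+k(r)\partial_r$, where $k\geq0$ vanishes near $\pm3$;
\item $X+\Pi$ has no closed orbits;
\item if the forward $Y$-orbit of $p\in B_0$ meets $B_0$ only at $p$, and $|r_0|\leq1$, then the forward orbit of $(p,r_0)$ under $X+\Pi$ stays in $\{|r|\leq2\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
A \emph{stage} consists of a smooth field $X$ on $P$, a smooth function $\ell$ without critical points, and a number $\rho\in(1,2]$, with the following properties.
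\begin{enumerate}
\item[(S1)] Near $B\cup\{|r|\geq2\}$ we have $\ell=r$ and $X=X_0+k(r)\partial_r$, where $k\geq0$ vanishes on $[-\rho,\rho]$ and near $\pm3$. Elsewhere $|\ell|<2$.
\item[(S2)] $X\ell\geq0$, with equality exactly on $K=\{|\ell|\leq\rho\}$.
\item[(S3)] There are coordinates $(x,y,\ell)\colon K\cong\T^2\times[-\rho,\rho]$ in which $X=mY_w$ for a positive function $m$ and a model field $Y_w$, and $B\cap K$ is wandering.
\end{enumerate}
The triple $(X_0,r,2)$ is a stage. For any stage, $\ell$ is nondecreasing along $X+\Pi$, and strictly increasing outside $K$ and where $\Pi\neq0$. So the closed orbits of $X+\Pi$ are closed orbits of $X$ in $K$.

\medskip
\emph{Claim. Given a stage and $n$, there is a stage $(X',\ell',\rho')$ with $X'$ arbitrarily close to $X$ and with no closed orbit of period at most $n$.}
\medskip

Work in the coordinates of (S3), and fix $1<\rho'<\rho''<\rho$. Choose a closed arc $J_0$ in the interior of $J_w$. Choose an open arc $J_1\supset J_w$ so small that $B\cap K$ misses $\{x\in\overline{J_1}\}$, and fix $x_*\notin\overline{J_1}$. Each nonclosed orbit in $K$ crosses $\{x=x_*\}$ once. Since $B\cap K$ is wandering, those which meet $B$ cross it with $y$ in a proper closed arc $\alpha\subset\T$. Choose a model field $Y_{w'}$ such that the time-one map $h$ of $w'\partial_x$ satisfies $h(\alpha)\cap\alpha=\emptyset$. The iterates of $\alpha$ are then disjoint, they miss $J_{w'}$, and they do not cover $\T\setminus J_{w'}$.

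By Lemma \ref{passage}, place on $J_0\times\T\times(-\rho'',\rho'')$ a passage close to $\partial_y$ whose output does not decrease $\ell$ and is $h\times\id$ for $|\ell|\leq\rho'$. Extend its speed $v$ to a small nonnegative function, supported in $J_1$ and positive on $J_w$. Adjust $v$ in $J_w\setminus J_0$, as in Step 1 above, so that $dx/(w+v)$ has integer integral over each of the two arcs between $x_*$ and $J_0$. Let $\zeta$ be a cutoff supported in $(-\rho,\rho)$ and equal to $1$ on $[-\rho'',\rho'']$. Put
\[
X^*=X+m\big(\zeta(\ell)\,v(x)\,\partial_x+Z\big).
\]
This is a small perturbation of $X$, supported in the interior of $K$ and away from $B$.

Let $\Sigma$ be the part of the exit annulus of the passage where $|\ell|\leq\rho'$, and let $K'$ be the union of the $X^*$-orbits through $\Sigma$. The return map to $\Sigma$ is $h\times\id$. So the flow on $K'$ is smoothly equivalent, up to a time change, to $Y_{w'}$ on $\T^2\times[-\rho',\rho']$. The return segment starting at $(y,\ell)\in\Sigma$ crosses $\{x=x_*\}$ at the same $(y,\ell)$, and outside $J_1$ it is a single segment of an old orbit. Thus it meets $B$ in a connected set, and only if $y\in\alpha$. By the choice of $h$, the set $B\cap K'$ is wandering for $Y_{w'}$.

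For a point of the passage, let $\ell_-\leq\ell_+$ be the values of $\ell$ where its orbit enters and exits. Let $\tau(x)$ rise from $0$ near the entrance to $1$ near the exit, with $\tau'>0$ wherever $0<\tau<1$. Define
\[
\ell'=(1-\tau)\ell_-+\tau\ell_+
\]
in the passage and $\ell'=\ell$ elsewhere. This is smooth, since $Z$ has compact support, and $X^*\ell'\geq0$. It has no critical points. This is clear where $\tau\in\{0,1\}$ or $X^*\ell'>0$. At the other points of the passage $\ell_+-\ell_-$ attains its minimum $0$, so $d\ell'=d\ell_-\neq0$. The output preserves the sets $\{\ell>\rho'\}$ and $\{\ell<-\rho'\}$, so $K'=\{|\ell'|\leq\rho'\}$.

Finally, let $k_1\geq0$ vanish on $[-\rho',\rho']$ and near $\pm3$, and be positive for $\rho'<|t|\leq2$. Using the flat metric on $P$, put $X'=X^*+\delta\,k_1(\ell')\nabla\ell'$ with $\delta>0$ small. Then $(X',\ell',\rho')$ is a stage. Each of its closed orbits crosses the passage, which takes arbitrarily long when $v$ is small. This proves the claim.

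\medskip
Use the claim to choose successive stages $X_n$ such that $X_n+\Pi$ has no closed orbit of period at most $n$. This is an open condition on a nonsingular field on $P$. So if the perturbations decrease fast enough, the $X_n$ converge smoothly to a field $X$ satisfying (1) and (2). For a point as in (3), the forward $X_n$-orbit leaves $B$ at once. By (S2) and (S3) it stays in $\{|r|\leq2\}$ and never returns to $B$, so it is also an orbit of $X_n+\Pi$. Passing to the limit gives (3).
\end{proof}

From now on, $\beta_0\colon[-3,3]\to[0,1]$ is a smooth function which vanishes exactly on $[-2,2]$ and equals $1$ near $\pm3$.

\subsection{The Loxodromic Mapping Conjecture}
\begin{proof}[Proof of Theorem \ref{D}]
Take a model field $Y_w$ and a small flow box $B_0$ around a point on a nonclosed orbit. Put
\[
X_0=\partial_y+(1-\beta_0(r))\,w(x)\,\partial_x+\beta_0(r)\,\partial_r .
\]
Let $\Pi$ be a nonnegative multiple of $\partial_r$, supported in the interior of $B$ and very large on $B_0'\times[-5/2,5/2]$ for a smaller box $B_0'$. Let $X$ be given by Proposition \ref{trap}, so close to $X_0$ that $dy(X)>0$. By (1), some orbit of $X+\Pi$ climbs from $r=-5/2$ to $r=5/2$ inside $B$.

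Extend $X+\Pi$ to $\T^2\times\R$ by $\partial_y+\partial_r$, and let $f$ be its return map to the cylinder $\{y=0\}$. By (2) it has no periodic points, and by (3) it has a bounded forward orbit. It also has an orbit running from $r=-\infty$ to $r=+\infty$. For large $|r|$ we have $f(x,r)=(x,r+1)$, which in the coordinate $z=e^{2\pi(r+ix)}$ is $z\mapsto e^{2\pi}z$. So $f$ extends smoothly to $S^2$, with a hyperbolic source and sink. The limit set of the bounded orbit is the required invariant set.
\end{proof}

\subsection{Plug insertions}
Fix a smooth transverse flow. A \defn{fence} is an embedding $\T\times[-1,1]\to M$ whose vertical segments are orbit segments, and whose bottom and top circles are respectively a positive and a negative transversal. A \defn{handle} is a pair of fences that meet transversally in exactly one common vertical segment.

\begin{lemma}\label{handle}
Let $\sigma$ be a vertical segment of the first fence of a handle, other than the common one. In any neighborhood of the handle there is a smooth plug, transverse to $\F$, which traps a nonempty open set of orbits entering as close to $\sigma$ as we like.
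\end{lemma}
\begin{proof}
Thicken the handle to a flow box $S\times[-1,1]$, where $S\subset\T^2$ is a neighborhood of $\{x=0\}\cup\{y=0\}$. The fences lie over these two circles, and $\sigma$ lies over $(0,1/2)$. Call a tangent vector of $S$ \emph{good} if it is positively transverse to $\F$ on $S\times\{-1\}$ and negatively transverse on $S\times\{1\}$. The good vectors form an open set, and a convex cone at each point. The field $\partial_y$ is good along $\{x=0\}$, and $\partial_x$ is good along $\{y=0\}$.

For small $\delta$, choose a model field $Y=Y_w$ with $J_w=[-\delta/2,\delta/2]$ and
\[
w\leq\delta\ \text{ for }|x|\leq\delta,\qquad w\geq1/\delta\ \text{ for }|x|\geq2\delta,\qquad\int_{|x|\geq\delta}\frac{dx}{w}\leq\delta .
\]
Let $S_0$ be the union of the annulus $\{|x|\leq\delta\}$ and the strip of orbit segments in $\{|x|\geq\delta\}$ through $\{1/2\}\times[-\delta,\delta]$. The strip lies in $\{|y|\leq2\delta\}$. The field $Y$ is good on $S_0$: its direction is close to $\partial_y$ on the annulus and to $\partial_x$ where $|x|\geq2\delta$, and the remaining points are near the origin, where both are good. The closure $B_0$ of $\T^2\setminus S_0$ is a flow box for $Y$, and $B=B_0\times[-3,3]$ is wandering.

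Let $\beta_1\colon\T^2\to[0,1]$ be smooth, positive exactly on the interior of $B_0$, and equal to $1$ outside a small compact neighborhood of $S_0$ in the interior of $S$ on which $Y$ is good. Put
\[
X_0=(1-\beta_0)Y+\beta_0\,\partial_r,\qquad\Pi=\beta_1(\partial_r-X_0).
\]
Then $X_0+\Pi$ is a convex combination of $Y$ and $\partial_r$. It is vertical near the boundary of $S\times[-3,3]$ and wherever $Y$ is not good. Compress it into a thin layer at the bottom of the flow box. In a thin layer at the top put its mirror image, obtained by reflecting $r$ and reversing time, which has horizontal direction $-Y$. For thin enough layers both fields are transverse to $\F$.

Now replace $X_0$ in both layers by a field $X$ from Proposition \ref{trap}, close enough to keep transversality. By (1) the result is still vertical near the boundary of each layer, and we rescale it to match the ambient field. By (2) and the mirror symmetry it is a plug.

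By (3), the points of the side $\{x=-\delta\}$ of $B$ near $(-\delta,1/2,0)$ never leave the bottom layer in forward time. Their backward orbits project into orbits of $Y$ in $B_0$ and cannot reach the set $\{\beta_1=1\}$. So they stay near $(0,1/2)$, and they descend at a rate eventually bounded below until they reach the bottom. This gives the open set of trapped orbits.
\end{proof}

\begin{lemma}\label{slide}
Let $D$ be a closed leaf or a closed disk in a leaf. Let $H$ be a diffeomorphism of $D$ isotopic to the identity relative to a neighborhood of $\partial D$. The flow can be changed in an arbitrarily thin flow collar on either side of $D$, remaining smooth and transverse, so that it crosses the collar by $H$.
\end{lemma}
\begin{proof}
In flow coordinates $T\F=\ker(dt+\alpha_t)$, with $\alpha_t=O(|t|)$. Let $Z_s$, $s\in[0,1]$, generate the isotopy, and use the field $\partial_t+\tau'(t)Z_{\tau(t)}$, where $\tau$ rises from $0$ to $1$ inside the collar. Since $\int dt/t$ diverges at $0$, we can make $|t\tau'(t)|$ as small as we wish.
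\end{proof}

\begin{definition}
A leaf $F$ of a region $U$ is \defn{pluggable in $U$} if one of the following holds.
\begin{enumerate}
\item[(P1)] $F$ is nonproper and has nontrivial linear holonomy.
\item[(P2)] $F$ contains oriented simple closed curves $a,b$, crossing once, with attracting holonomy on the negative side, and their copies in a leaf $F'\subset U$ have attracting holonomy on the positive side. Here either $F'=F$, or $F$ and $F'$ are distinct and are the lower and upper border leaves of a product $V\subset U$.
\end{enumerate}
\end{definition}

\begin{lemma}[Plug Insertion]\label{insert}
Let $F$ be pluggable in $U$. Then $U$ is not one-way. Moreover, let $X$ be a smooth transverse flow, transient on $V$ if $V$ occurs, and let $C\subset F$ be a closed disk. Then $X$ can be changed in a compact subset of $U$ to a smooth transverse flow, each of whose closed orbits agrees outside $U$ with a closed orbit of $X$ that misses $C$.
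\end{lemma}
\begin{proof}
We first construct handles in $U$. Since a fence is a free homotopy, this also shows that $U$ is not one-way. The annuli we build will have positive top and negative bottom circles, and become fences when their direction is reversed.

\emph{Handles in case (P2).} Over $a\cup b$ take the orbit segments from $F$ to $F'$, which are points if $F'=F$. Extend the segment over the crossing point slightly at both ends. Holonomy along $a$ carries the extended segment into its own interior. So the leafwise paths of its two endpoints can be tilted, the upper one upward and the lower one downward, into closed transversals. These bound a fence over $a$. The same construction over $b$ completes a handle.

\emph{Handles in case (P1).} Put $F'=F$. Linear holonomy is a homomorphism to $\R_{>0}$, so some simple closed curve $a\subset F$ has linearly contracting holonomy. Let $A\subset F$ be an annulus around it, with coordinates $(y,s)\in\T\times[-1,1]$ and $a=\{s=0\}$. Put $p_0=(0,0)$. As $F$ is nonproper, a thin flow box over $A$ contains a half-infinite strip of $F$ that spirals toward $A$. Name the sides of $A$ so that the strip lies in the component of $F\setminus A$ adjacent to $\{s=1\}$.

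Let $\Gamma$ be the ray of the strip over $\{s=-1/2\}$. Choose a smooth embedded ray $b\subset F$ which starts at $p_0$, leaves $A$ along $\{y=0,\ s\geq0\}$, never returns to $A$, and eventually coincides with $\Gamma$. Its closure in $M$ is the union of $b$ and the circle $\{s=-1/2\}\subset A$.

Let $\sigma_\eta$ be the orbit segment through $p_0$ for times in $[-\eta,\eta]$, and transport it along $b$ by holonomy. For small $\eta$ this sweeps out a uniformly thin ribbon. The ribbon is embedded: along $\Gamma$ the segment lies within a fundamental domain of the contraction, and any compact part of $b$ is at positive distance from the far tail of $\Gamma$. Build a fence over $a$ from $\sigma_\eta$ as before. The ribbon meets it only in $\sigma_\eta$.

Cut the ribbon far along $\Gamma$, where its distance from $A$ is much smaller than $\eta$. Continue it by holonomy over an arc that crosses $\{-1/2\leq s\leq0\}$ and arrives at $p_0$ along $\{y=0\}$. It ends in the interior of $\sigma_\eta$. Tilt the upper edge upward and the lower edge downward, very slightly up to the cut and by the remaining amount over the last arc, so that the ribbon closes up smoothly on $\sigma_\eta$. The last piece stays within $O(\eta)$ of $\{-1/2\leq s\leq0\}\subset A$ and lies over $s>-1/2$, so it meets nothing else. This is the second fence of a handle.

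\emph{Trapping the disk.} Let $q\in a$ be a point other than the crossing point, and let $D\subset F$ be a disk containing $C$ and $q$ in its interior. Lift $D$ along the flow to leafwise disks $D_-$ just below $F$ and $D_+$ just above $F'$, bounding an embedded flow box. In case (P1) choose them in leaves other than $F$. In case (P2) choose them to miss the segments from $F$ to $F'$ over $a\cup b$. Then thin enough handles miss $D_\pm$.

Insert a plug from Lemma \ref{handle}, disjoint from $D_\pm$, with $\sigma$ the segment over $q$. There is a nonempty open set $O\subset D$ such that no orbit entering the box over $O$ reaches $D_+$. Choose a diffeomorphism $H$ of $D$, isotopic to the identity relative to a neighborhood of $\partial D$, with $H(C)\subset O$. By Lemma \ref{slide}, insert $H$ just below $D_-$ and $H^{-1}$ just above $D_+$, in collars that miss the plug. Without the plug these two changes cancel, so they keep the same closed orbits and reroute those through $C$ over $O$. The plug then destroys these orbits and creates no others.
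\end{proof}

\section{Holonomy in base regions}\label{s5}

\subsection{Overview}
This section proves a dichotomy which plays the role of the one for connecting junctures in \cite{BR}.

\begin{proposition}\label{dichotomy}
A base region is either coherent or contains a pluggable leaf.
\end{proposition}

\subsection{Thin cycles}
We need a distortion estimate in the spirit of Kopell's lemma. Let $W$ be suspended over $L$, and let $\theta\colon L\to(0,\infty)$ be the return time of a smooth flow transient on $W\setminus L$. It is bounded, and $\int_L\theta<\infty$ because $W$ has finite volume. Call a sequence $z_k$ of finite unions of oriented closed curves in $L$ \defn{thin} if $\int_{z_k}\theta\,ds\to0$, where $ds$ is arclength.

\begin{lemma}\label{thin}
If $z_k$ is thin, there are $g_k\in\pi_1L$ homologous to $z_k$ whose holonomies on a fixed fiber of $W\setminus L$ converge uniformly to the identity.
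\end{lemma}
\begin{proof}
By the distortion of an interval map $h$ we mean the oscillation of $\log h'$. Since $\F$ is $C^2$ and $M$ is compact, holonomy along a path of length at most $1$ from $p$ changes $\theta$ by a bounded factor and has distortion $O(\theta(p))$. Hence holonomy along a loop $\gamma$ has distortion $O(\int_\gamma\theta\,ds)$; very short loops have trivial holonomy. It fixes the endpoints of its fiber, so it moves points by a fraction $O(\int_\gamma\theta\,ds)$ of that fiber.

Along a minimizing geodesic of $L$, unit balls with centers spaced $2$ apart are disjoint. So $\int\theta\,ds$ is uniformly bounded along such geodesics, and so is the distortion. Join each curve $\gamma$ of $z_k$ to the base point by a minimizing geodesic. The resulting based loop moves points of the base fiber by $O(\int_\gamma\theta\,ds)$. Let $g_k$ be the product of these loops.
\end{proof}

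\subsection{Comparing gaps}
\begin{lemma}\label{match}
Suppose $W$ is suspended over $L$, has a gap, and has no pluggable leaf. There is a nonzero $j\in H^1(L;\R)$ such that:
\begin{enumerate}
\item each gap has a transverse measure of class $j$ or contains a leaf closed in the gap;
\item $\varphi^*j=\lambda j$ for some $\lambda>0$;
\item $j(z_k)\to0$ for every thin sequence $z_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{lms}, each gap $V$ has a transverse measure or a closed leaf. In the first case $\pi_1L$ acts on a fiber of $V$ by translations of the measure coordinate. In the second, the leaf meets the fiber in a closed discrete orbit. As there is no global fixed point, this orbit is ordered like $\Z$, and $\pi_1L$ acts on it by translations. Either way the translation lengths define a nonzero class $-j_V$. A loop with $j_V>0$ moves every point of the fiber down, and a loop with $j_V<0$ moves every point up.

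If $V\subset L\times(0,1)$, Lemma \ref{thin} shows that $j_V(z_k)\to0$ for thin sequences. It follows that $j_V$ vanishes on each separating simple closed curve $\gamma$. This is clear if one side of $\gamma$ is compact. Otherwise take a smooth proper Lipschitz function $L\to[0,\infty)$. The parts of its high regular level sets on one side of $\gamma$ are homologous to $\pm\gamma$, and by the coarea formula they include a thin sequence. Applying deck transformations, we see that $j_V$ vanishes on separating curves for every gap $V$.

Let $V'$ be a gap above $V$, but not above the next deck translate of $V$. Suppose $j_{V'}$ is not a positive multiple of $j_V$. Exhaust $L$ by compact connected subsurfaces whose boundary curves each separate $L$. On a large one, both classes are nonzero and not positively proportional, and they descend to the closed surface obtained by capping it off. Primitive homology classes are dense in direction and are represented by nonseparating simple curves. So there is such a curve $a\subset L$ with
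\[
j_V(a)<0<j_{V'}(a).
\]
Take a simple curve $b$ crossing $a$ once. After many Dehn twists about $a$, it satisfies the same inequalities.

Let $F$ be the level leaf at the top of $V$ and $F'$ the one at the bottom of $V'$. The closed slab between them is disjoint from its deck translates, so it projects injectively to $W$. Thus $F$ satisfies (P2), a contradiction. So $j_{V'}$ is a positive multiple of $j_V$. Any two gaps are joined by a finite chain of such comparisons, and the lemma follows.
\end{proof}

\subsection{Proof of the dichotomy}
\begin{proof}[Proof of Proposition \ref{dichotomy}]
Let $U$ be a base region with no pluggable leaf and no transverse measure. By Theorem \ref{lms}, some leaf $L$ is closed in $U$. Take a smooth flow transient on $U\setminus L$, and consider the component of $U\setminus L$ with lower border leaf $L$. Some complete orbit lies in $U$. It crosses $L$ and then this component, so the upper border leaf lies in $U$ and must be $L$ too. The union of the component and $L$ is open and closed in $U$. Hence $U$ is suspended over $L$, and Lemma \ref{match} provides a class $j$.

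It remains to consider a gap $V$ that contains a closed leaf $L_1$. The same flow shows that $V$ is suspended over $L_1$. The return map $\varphi_1$ generates the deck group of the projection $L_1\to L$ along the flow. This projection is uniformly locally bilipschitz, and the return times of $L_1$ over a point $p\in L$ add up to at most $\theta(p)$. So for any loop $\gamma\subset L_1$, the loops $\varphi_1^n\gamma$ form a thin sequence both as $n\to+\infty$ and as $n\to-\infty$.

If $V$ had a gap of its own, Lemma \ref{match} would give a nonzero $j_1\in H^1(L_1;\R)$ and $\lambda_1>0$ with $\lambda_1^nj_1(\gamma)\to0$ in both directions, for every $\gamma$. This is impossible. So $V$ is fibered by its leaves over the circle. Pulling back a length measure gives a transverse measure whose class is a positive multiple of $j$. Thus $U$ is coherent.
\end{proof}

\section{Constructing aperiodic flows}\label{s6}

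\subsection{Smooth flows}
A general position argument takes the place of the Smale flows used in \cite{BR}.

\begin{proposition}\label{smooth}
If every base region contains a pluggable leaf, then $\F$ has a $C^\infty$ transverse aperiodic flow.
\end{proposition}
\begin{proof}
Let $U_1,\dots,U_n$ be the base regions, let $F_i$ be pluggable in $U_i$, and put $F=\bigsqcup F_i$. No component of $M\setminus\overline F$ contains a base region, so all are products by Lemma \ref{base}. By Lemma \ref{glue} there is a smooth transverse flow $X$ all of whose orbits meet $F$ at bounded intervals. It is transient on any product $V$ occurring in (P2), since $V$ misses $\overline F$. By the Kupka--Smale theorem we may assume that $X$ has countably many closed orbits.

Only countably many points of $F$ lie on closed orbits. The triples of distinct points of $F$ on a common orbit form a countable union of surfaces in the 6-manifold $F^3$. By multijet transversality, the 1-skeleton of a generic smooth triangulation of $F$ misses the closed orbits and contains no such triple. A nonclosed orbit meets $F$ in infinitely many points, so every orbit meets an open triangle. By compactness, finitely many closed disks in distinct open triangles meet every orbit. Those in $F_i$ lie in a single closed disk $C_i\subset F_i$.

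Apply Lemma \ref{insert} to each $C_i$ in turn. The $U_i$ are disjoint, so a closed orbit of the resulting flow would give a closed orbit of $X$ missing every $C_i$. There is none.
\end{proof}

\subsection{Resonant foliations}
A resonant foliation is one-way, so it has no fences. We insert only half of a plug, along the unstable lamination of the monodromy.

\begin{proposition}\label{resonant}
A resonant foliation has a $C^1$ transverse aperiodic flow.
\end{proposition}
\begin{proof}
Reversing the coorientation and negating $(dx,dy)$ if necessary, we may assume that the return map to $L$ is isotopic to $\psi$ and that $\psi^*dx=\mu\,dx$ with $\mu>1$.

\emph{Step 1: Opening the cone points.} This is the derived-from-pseudo-Anosov construction; compare \cite{Car}. Fix $1<\nu<\mu$. Compose $\psi$ with a vertical stretch supported near the cone points, to obtain a homeomorphism $g$ that is linear, of the form $(\mu x,\nu y)$, near them. Away from them $g$ is smooth, with local form $(\mu x+\mathrm{const},k(x,y))$, where $0<k_y\leq\nu$.

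Write $\mu^{-n}g^n_*\partial_x=\partial_x+\zeta_n\partial_y$. The differences $\delta_n=\zeta_{n+1}-\zeta_n$ satisfy $\delta_{n+1}\circ g=\mu^{-1}k_y\delta_n$. Differentiating, we find that the suprema of $|\delta_n|$, $|\partial_y\delta_n|$, $|\partial_x\delta_n|$ obey a triangular system of linear inequalities with diagonal entries $\nu/\mu$, $1/\mu$, $\nu/\mu^2$. So the fields converge in $C^1$, off the cone points, to a field $Y$ with $dx(Y)=1$ and $g_*Y=\mu Y$.

Let $P$ be the basin of repulsion of the cone points. Spreading out the linear coordinates by $g$ identifies each component of $P$ with an infinite flat cone. In these coordinates, which we use on $P$ from now on, $g$ is linear and $Y=\partial_x$. The compact set $\Lambda=L\setminus P$ is invariant under $g$ and $Y$. The field $Y$ has no closed orbit, since $g^{-n}$ would turn it into arbitrarily short closed orbits in $\Lambda$.

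Call a horizontal prong of a cone \emph{incoming} if $x<0$ along it and \emph{outgoing} otherwise. By (R2) we can select one incoming prong in each cone so that $g$ permutes the selected prongs. Let $\Lambda'$ be the union of $\Lambda$ and the tails $\{x\leq-1\}$ of the selected prongs. It is closed. Let $b$ be a $C^1$ function on $L$ comparable to the square of the distance to $\Lambda'$.

There is $N$ such that $b\geq\mathrm{const}\cdot(1+|x|)^{-N}$ along each unselected prong, and along the end $x\to+\infty$ of each horizontal line, with a positive constant depending on the line. Indeed, for $n$ the integer part of $\log_\mu|x|$, the map $g^{-n}$ takes such a point to one at a definite distance from $\Lambda$ and the selected prongs. These sets are invariant, and $g^{-1}$ is Lipschitz.

\emph{Step 2: Half a plug.} Cut off $Y$ inside $\{|x|,|y|<1/2\}$ to a $C^1$ field $Y_0$ that vanishes near the cone points. Let $\chi\colon[-1,1]\to[0,1]$ be a bump function with $\chi(0)=1$. Put $\eps=1/(2N)$, and for large $K$ consider the nonsingular $C^1$ field
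\[
W=\chi(r)\,Y_0+K\big(|r|^{1+\eps}+b\big)\,\partial_r\qquad\text{on }L\times[-1,1].
\]
It has no closed orbits, and orbits entering over $\Lambda$ never exit. If $b\geq\beta$ along an orbit segment, where $0<\beta\leq1$, then its duration is at most
\begin{equation}\label{time}
\frac1K\int_{-1}^1\frac{dr}{|r|^{1+\eps}+\beta}=O\big(K^{-1}\beta^{-\eps}\big).
\end{equation}
Every orbit entering over $P$ exits. Otherwise $r\to0$ along it. Its projection cannot tend to a zero of $Y_0$, where $b>0$, so it runs out a horizontal line with $x\sim t$. Then \eqref{time}, applied to the times $[t/2,t]$, gives $t=O(t^{1/2})$, which is absurd.

So $W$ has a transition map $T\colon P\to P$. It is an orientation-preserving embedding, it moves points forward along horizontal lines, it sends each prong into itself, and it is the identity near the cone points. It sends each selected prong into its segment $[-1,0]$, since orbits cannot cross $r=0$ over the tail. On an unselected incoming prong it moves points by $O(K^{-1}(1+|x|)^{1/2})$, by \eqref{time}. Fix $K$ so that this displacement is less than $(1-1/\mu)|x|$ for $x\neq0$.

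Now $f=gT$ multiplies $|y|$ by $\nu$, and it strictly increases $|x|$ on the unselected prongs. Let $P_0$ be a cone of least period $m$ under $g$. Then $f^m$ sends the selected prong of $P_0$ into its segment $[-\mu,0]$, and all fixed points of $f^m$ in $P_0$ lie in that segment.

\emph{Step 3: Cancelling the fixed points.} The half-plane $\{x\leq0\}$ around the selected prong has coordinates $(x,y)$. Extend them to a homeomorphism $P_0\cong\R^2$ conjugating $g^m$ to $(\mu^mx,\nu^my)$. This is possible because the complementary sector, minus its apex, has a closed annulus as its quotient by $g^m$. In these coordinates $y\circ f^m=\nu^my$ on a thin rectangle $[-2\mu,\eta]\times[-\eta,\eta]$, and $f^m$ is linear on $[0,\eta]\times\{0\}$.

Let $H$ be a homeomorphism supported in the rectangle which preserves $y$, does not decrease $x$, and carries $[-\mu,0]\times\{0\}$ into $\{x>0\}$. A fixed point of $Hf^m$ would lie in the rectangle, and so would have $y=0$. But $Hf^m$ strictly increases $x$ on that segment. So $Hf^m$ has no fixed point in $P_0$.

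Do this for one cone $P_0$ in each cycle, and let $H$ denote the product of the corrections. Approximate $Hg$ uniformly by a diffeomorphism $g'$, changing it only on a fixed compact subset of $P$. For close approximations $(g'T)^m$ still has no fixed point in $P_0$. Otherwise the periodic orbits would meet a fixed compact subset of $P$, and would subconverge to one of $HgT$.

By Brouwer's theorem \cite{Bro}, an orientation-preserving homeomorphism of the plane with no fixed point has no periodic point. This also holds for embeddings of the plane in itself, since an embedding extends to a homeomorphism of its direct limit, which is a plane, with the same periodic points. So $g'T$ has no periodic points in $P$.

\emph{Step 4: Transversality.} Take a smooth flow transient on $M\setminus L$. By Lemma \ref{slide} we may assume that its return map is $g'$. Let $V$ be a gap, viewed as a bundle over $L$ whose fibers are orbit segments. We seek a section of $V$ on which the lift of $Y$ is positively transverse to $\F$ over the support of $Y_0$.

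Cover $L$ by finitely many disks, with a partition of unity $\chi_i$ and primitives $x_i$ of $dx$. Over each disk the transverse measure has a primitive $m_i$, which is constant on leaves and maps each fiber onto $\R$. By (R3) we can normalize these so that $m_i-x_i$ is independent of $i$. Approximate $m_i$ uniformly by a $C^1$ function $m_i'$ that is constant on leaves and has positive derivative along the fibers. The zero set of $\Psi=\sum\chi_i(m_i'-x_i)$ is a section. If $\widehat Y$ is the lift of $Y$ tangent to the leaves, then
\[
\widehat Y\Psi=-1+\sum_i(Y\chi_i)(m_i'-m_i)<0
\]
over the support of $Y_0$. So the lift of $Y$ tangent to the section is positively transverse there. Approximate this section by a smooth one.

Insert $W$ in a thin flow collar of the section, rescaled to match the ambient field. The resulting $C^1$ flow is transverse to $\F$. A closed orbit would either lie in the collar or give a periodic point of $g'T$, so there is none.
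\end{proof}

\subsection{Proof of the Characterization Theorem}
\begin{proof}[Proof of Theorem \ref{A}]
Suppose (1) and (2) hold. By Lemma \ref{base}, the given region contains a base region, which is also one-way. It has no pluggable leaf by Lemma \ref{insert}, so it is coherent by Proposition \ref{dichotomy}. By Theorem \ref{force}, $\F$ forces closed orbits.

If (1) fails, no base region is coherent, by Lemma \ref{oneway}. So each contains a pluggable leaf, and Proposition \ref{smooth} applies. If (2) fails, Proposition \ref{resonant} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
For a resonant foliation, the periods of $dx$ form a nonzero subgroup of $\R$ invariant under multiplication by $\lambda^{\pm1}$, with $\lambda\neq1$. So they are dense, the noncompact leaves are locally dense, and the depth is not finite.
\end{proof}

For the same reason $\lambda=1$ in any coherent region of finite depth, so Section \ref{s3} then needs no hyperbolic geometry. Corollary \ref{B} therefore also holds if ``atoroidal'' only means that there is no embedded incompressible torus.

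\begin{proof}[Proof of Corollary \ref{C}]
The only region is $M$, and there is no closed leaf, so $\F$ is not resonant. By Theorem \ref{lms}, either $M$ has a transverse measure or some leaf satisfies (P1). In the first case $\F$ has no holonomy and $M$ is one-way. In the second, $\F$ has holonomy and $M$ is not one-way.
\end{proof}

We end with a foliation that forces closed orbits but fails the criterion of \cite{BR}.

\begin{example}\label{ex}
Choose a pseudo-Anosov class on a closed surface $L$, of dilatation $\mu$, whose action on $H^1(L;\R)$ has no eigenvalue $1$ and has a positive eigenvalue $\lambda\neq\mu^{\pm1}$. Such classes exist, since composing with high powers of a suitable pseudo-Anosov element of the Torelli group raises the dilatation without changing this action. Let $M$ be the mapping torus of an area-preserving representative, so that $b_1(M)=1$. Define $\F$ on $L\times[0,1]$ by $dt+u(t)\omega=0$, where $u\geq0$ is a bump function and $\omega$ represents a $\lambda$-eigenvector. Then $M$ is coherent and $\F$ is not resonant, so $\F$ forces closed orbits.

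Let $\F'$ be $C^0$-close to $\F$. It is not a fibration, because $\F$ has a closed transversal in $L\times(0,1)$, which is rationally null-homologous. So if $\F'$ has a locally top-depth region, that region misses some closed leaf $S$. This leaf is transverse to the volume-preserving field $\partial_t$, so its class is a positive multiple of $[L]$. Hence every orbit of $\partial_t$ meets $S$, and the region is a product.
\end{example}

\end{document}
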